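\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Col}{\mathsf{Col}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\X}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\alg}{\mathtt{ALG}}
\newcommand{\Refine}{\mathtt{Refine}}
\newcommand{\Clean}{\mathtt{Clean}}
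\newcommand{\Deflate}{\mathtt{Deflate}}
\newcommand{\Split}{\mathtt{Split}}

\title{A fast and robust covariance estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose an adversary replaces an $\eps$-fraction of $n$ samples from a centered hypercontractive subgaussian distribution on $\R^d$ with covariance $\Sigma$. We give a spectral algorithm that finds $\widehat\Sigma$ with $\frac12\Sigma\preceq\widehat\Sigma\preceq\frac32\Sigma$ for every $\eps$ below a constant, provided $n=\widetilde\Omega(d+\eps^2d^2)$. This sample size matches the low-degree lower bound up to logarithmic factors. The runtime is $\tO(n^\omega)$, where $\omega$ is the matrix multiplication exponent. It drops to $\tO(n^2d^{\omega-2})$ once $\eps\le1/\mathrm{polylog}(n)$, and it never depends on the condition number of $\Sigma$. The estimator of Duchi, Haque and Kuditipudi requires $\eps=\tO(d^{-1/2})$ and takes time $(n+d)^{\omega+1/2}$. In that regime ours needs only $\tO(d^\omega)$ time. The Sum-of-Squares estimators of Diakonikolas, Hopkins, Pensia and Tiegel need quasipolynomial time to reach our sample size over the whole range.
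\end{abstract}

\section{Introduction}
\subsection{Problem formulation}

Let $\mathcal Z=\{Z_1,\dots,Z_n\}$ be i.i.d.\ from a distribution $P$ on $\R^d$ with mean zero and covariance $\Sigma$, which may be singular. We observe an \emph{$\eps$-contamination} $\mathcal X=\{X_1,\dots,X_n\}$: an adversary inspects $\mathcal Z$ and changes at most $\eps n$ of its points. An estimate $\widehat\Sigma$ has \emph{relative error} $\alpha$ if
\[
(1-\alpha)\Sigma\preceq\widehat\Sigma\preceq(1+\alpha)\Sigma .
\]

\begin{definition}[Hypercontractive subgaussian]\label{def:subg}
For $\sigma\ge1$, we call $P$ $\sigma^2$-hypercontractive subgaussian if $\E\exp\ip Zv\le\exp(\sigma^2v^T\Sigma v/2)$ for every $v\in\R^d$.
\end{definition}

For this class, \citet{DHK} obtain relative error $1/2$ from $\tO(d)$ samples in time $(n+d)^{\omega+1/2}$, provided $\eps=\tO(d^{-1/2})$. They leave larger $\eps$ open. We remove the restriction on $\eps$ and the extra $1/2$ in the exponent.

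\begin{theorem}[Informal]\label{thm:informal}
Let $P$ satisfy Definition~\ref{def:subg} with $\sigma=O(1)$. Let $\eps$ be at most a small constant, and let $n=\widetilde\Omega(d+\eps^2d^2)$. With probability at least $1-1/n$, our algorithm $\alg$ achieves relative error $1/2$ in time $\tO(n^\omega)$. If $\eps\le1/\mathrm{polylog}(n)$, the time is $\tO(n^2d^{\omega-2})$ and the error is
\[
\tO\Big(\sqrt\eps+(\eps^2d^2/n)^{1/4}+\sqrt{d/n}\Big).
\]
\end{theorem}

For $\eps\le d^{-1/2}$ and $n=\tO(d)$, the runtime is $\tO(d^\omega)$, the cost of forming the sample covariance. For $n\le d^2$, the AM--GM inequality shows that the error is $\tO(\eps\sqrt d+\sqrt{d/n})$, which recovers the rate of \citet{DHK} up to logarithms. The term $d$ in the sample size is statistically necessary. The term $\eps^2d^2$ is necessary for low-degree tests, up to logarithms \citep{MW,DHPT}.

The result has three limitations. Our logarithmic factors are large. For $n\gg d$, the runtime exceeds the $nd^{\omega-1}$ needed for the sample covariance. We also do not address the second theorem of \citet{DHK}, on moment bounded distributions.

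Section~\ref{sec:alg} presents $\alg$. Section~\ref{sec:good} lists what it needs from the uncontaminated data, and Section~\ref{sec:analysis} analyzes it under those conditions. Section~\ref{sec:subg} verifies the conditions and states Theorem~\ref{thm:informal} formally.

\subsection{Related work}

Efficient robust estimation in high dimensions began with \citet{DKKLMS} and \citet{LRV}. For Gaussians, \citet{CDGW} and \citet{LY} estimate the covariance in relative Frobenius norm at nearly the cost of matrix multiplication. They use $\Omega(d^2)$ samples, and their runtimes grow with the logarithm of the condition number. In relative operator norm, the Sum-of-Squares (SoS) estimator of \citet{KSS} needs $\Omega(\eps d^2)$ samples.

Apart from \citet{DHK}, the closest work is that of \citet{DHPT}. For each $\gamma>0$, their SoS estimator uses $\tO(\eps^2d^{2+2\gamma}+d^{1+\gamma})$ subgaussian samples and $n^{O(1/\gamma)}$ time. Theorem~\ref{thm:informal} attains $\gamma=0$ without solving a semidefinite program. More recently, \citet{HT} give SoS estimators under bounded moments for $\eps\lesssim d^{-1/2}$, and \citet{ABCS} study robust regression with a subquadratic number of samples.

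Several of our ingredients are borrowed. From \citet{DHK} we take the ideas of whitening each half of the data by the other half and of filtering inside a small set of suspicious points. Reshaping a tensor to obtain a fast spectral method is in the spirit of \citet{HSSS}. Our routine $\Clean$ combines the spectral cleaning of \citet{IS} with scores like those of \citet{DHL}. The routine $\Deflate$ uses the randomized range finder \citep{HMT}, outlier removal by leverage \citep{DV}, and a quantitative form of an argument of \citet{Fl}. The routine $\Split$ uses matrix multiplicative weights \citep{AK}. To pass from Gaussian to subgaussian data, we use the comparison theorem of \citet{vH} and a coupling of the kind used by \citet{HST}.

\subsection{Notation}

\paragraph{Matrices.} We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\circ$ for the entrywise product, and $P_E$ for the orthogonal projector onto $E$. The principal submatrix of $M$ on $R$ is $M_R$. The compression of an operator $\cM$ to a subspace $\cS$ is $\cM_\cS=P_\cS\cM P_\cS$.

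\paragraph{Data.} From now on the sample size is $2n$, and the data form two halves of size $n$. Write $Z_i=\Sigma^{1/2}z_i$, where the $z_i$ are i.i.d., isotropic and $\sigma^2$-subgaussian. If $\Sigma$ is singular, we give $z_i$ an independent standard Gaussian component in $\ker\Sigma$. Let $G=\{i:X_i=Z_i\}$, and let $B$ be its complement. When we work inside one half, we index it by $[n]$.

\paragraph{Constants.} Let $\ell=\log n$. The letters $C,c$ denote universal constants and $L$ denotes a factor $(C\sigma\ell)^C$. All three may change from line to line, and $\tO$ hides a factor $L$. ``With high probability'' means with failure probability $\tO(n^{-10})$.

\paragraph{Computation.} We count real arithmetic operations, square roots, exponentials and random draws. Fix any $\omega>2$ such that $q\times q$ matrices can be multiplied in time $O(q^\omega)$. Pseudoinverses, Cholesky factors and orthonormal bases then also cost $O(q^\omega)$. A symmetric matrix can be diagonalized with backward error $n^{-C}$ in time $\tO(q^\omega)$ \citep{BGKS,Sh}. Only $\Split$ diagonalizes. It does so for matrices of norm $n^{O(1)}$, and its analysis has constant slack, so we suppress this error.

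\section{Algorithm description}\label{sec:alg}

The algorithm has two versions. Version I is faster. Version II is for $n\ge Ld^2$ and tolerates constant $\eps$. Rounding up where an integer is needed, set
\begin{gather*}
s=\lfloor2\eps n\rfloor+1,\quad t=s+d,\quad m=\min\{d,\lfloor\sqrt n\rfloor\},\quad k=Cm,\quad \bar m=k\lceil C\ell^2\rceil,\quad h=C\ell,\\
b=C\sigma^2(d+\ell),\quad n_0=C\sigma^4d\ell^2,\quad s_0=C(\eps n_0+\ell),\quad \gamma=1/(32d),\\
(\kappa,p)=(L_1nd/m,\ m/t)\ \text{ in version I},\qquad (\kappa,p)=(C\sigma^4n,\ 1)\ \text{ in version II}.
\end{gather*}
The constant in $n_0$ is large compared with those in $b$ and $s_0$. The threshold $\kappa$ is chosen last, with $L_1$ a sufficiently large factor of the form $L$. A \emph{subsample} of a half contains each of its indices independently with probability $n_0/n$.

\begin{algo}[$\alg$]\label{alg:main}
Maintain a set $I'$ inside one half, and let $H=\frac1{n_0}\sum_{i\in I'}X_iX_i^T$ at all times. Initially $I'=I$ is a subsample of the first half.
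\begin{enumerate}
\item Repeat $\lfloor\log_2d\rfloor+1$ times:
\begin{enumerate}
\item Set $H_{\rm old}\leftarrow H$.
\item Repeat $C\ell$ times: run $R\leftarrow\Refine(H)$ on the half not containing $I'$, draw a fresh subsample $I$ of that half, and set $I'\leftarrow R\cap I$.
\item Let $Y$ have rows $X_i^T/\sqrt{n_0}$ for $i\in I'$, and put
\[
\Pi=YH^\dag Y^T,\qquad \Pi'=Y(H+\gamma H_{\rm old})^\dag Y^T,\qquad \pi_i=(\Pi-\Pi')_{ii}.
\]
While the $s_0$ largest $\pi_i$ sum to more than $\frac1{16}\sum_i\pi_i$, delete one of these $s_0$ indices from $I'$, with probability proportional to $\pi_i$, and update the scores.
\end{enumerate}
\item Run $R\leftarrow\Refine(H)$ on the half not containing $I'$. Return $\frac1n\sum_{i\in R}X_iX_i^T$.
\end{enumerate}
\end{algo}

The routine $\Refine$ works with whitened points $x_1,\dots,x_n$, the rows of a matrix $\X$. For a subspace $E\subseteq\R^d$ and a matrix $U\in\R^{n\times d}$ with rows $u_i$, define
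\[
K_E=(\X P_E\X^T)\circ(\X\X^T),\qquad \cK(U)=\big((\X\X^T)_{\rm off}\circ(\X U^T)\big)\X ,
\]
where ``off'' zeroes the diagonal. The operator $\cK$ is symmetric, and
\begin{equation}\label{eq:forms}
w^TK_Ew=\Big\|\sum_iw_iP_Ex_ix_i^T\Big\|_F^2,\qquad
\ip U{\cK U}=\sum_{i\ne j}\ip{x_i}{x_j}\ip{u_i}{x_j}\ip{u_j}{x_i}.
\end{equation}

\begin{algo}[$\Refine(H)$]\label{alg:refine}\leavevmode
\begin{enumerate}
\item Find $M\in\R^{d\times d}$ with $M^TM=H^\dag$. Let $R_0=\{i:X_i\in\Col(H),\ \|MX_i\|^2\le b\}$. Put $x_i=MX_i$ for $i\in R_0$ and $x_i=0$ otherwise. Set $R\leftarrow R_0$.
\item Perform $C\ell$ \emph{sweeps}. In version II, a sweep is $R\leftarrow\Split(I_n,R)$. In version I, it is
\begin{align*}
(R_1,F_1,E)&\leftarrow\Deflate(\cK,R),\\
(R_2,F_2,E')&\leftarrow\Deflate(U\mapsto K_EU\text{ on }\R^{n\times(\bar m+1)},\,R),\\
R&\leftarrow R_1\cap R_2\cap\Split(F_1,R)\cap\Split(F_2,R).
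\end{align*}
\item Let $S=R_0\setminus R$ and $\kappa_S=C\sigma^2(d+\ell+\sqrt{n|S|})$. Return $R\cup\Clean((\X\X^T)_S,\kappa_S,S)$.
\end{enumerate}
\end{algo}

\begin{algo}[$\Clean(M,\kappa',R)$]
Repeat the following steps.
\begin{enumerate}
\item For $i\in R$, let $\tau_i$ be the average of $(M_R^hg)_i^2$ over $C\ell$ standard Gaussian vectors $g$. Let $\tau=\sum_i\tau_i$. If $\tau\le(8\kappa')^{2h}$, return $R$.
\item Delete indices from $R$ one at a time, with probability proportional to $\tau_i$, until the deleted scores sum to at least $2^{-10}\tau$.
\end{enumerate}
\end{algo}

\begin{algo}[$\Deflate(\cM,R)$, for a symmetric operator $\cM$ on $\R^{n\times q}$]
Append $\bar m$ auxiliary coordinates to $\R^n$, and extend $\cM$ by zero. Maintain a matrix $Y$ with $n+\bar m$ rows, initially with no columns, and a subspace $E\subseteq\R^q$, initially zero. Whenever $i$ leaves $R$, zero row $i$ of $Y$. Let $\cL$ consist of the vectors that vanish on $[n]\setminus R$ and are orthogonal to $\Col(Y)$. Let $\cS=\cL\otimes E^\perp$. Repeat $\bar m/k$ times:
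\begin{enumerate}
\item Draw standard Gaussian matrices $\Xi,\Omega,\Omega'$, the last two with $k$ columns. Set $U=\cM_\cS^h\,\Xi$.
\item Pad an orthonormal basis of $\Col(U\Omega)$ with zero vectors to get $y_1,\dots,y_k$. Append the columns $y_a+e_a$ to $Y$, where $e_1,\dots,e_k$ are unused auxiliary coordinate vectors. Add $\Col(U^T\Omega')$ to $E$.
\item Delete from $R$ each $i$ whose row of $U$ satisfies $\|u_i\|^2>\|U\|_F^2/(Ct)$.
\item Call $(P_{\Col(Y)})_{ii}$ the leverage of $i$. While some $i\in R$ has leverage above $2p$, delete all $i\in R$ with leverage above $p$.
\end{enumerate}
Return $(R,F,E)$, where $F$ consists of the first $n$ rows of an orthonormal basis of $\Col(Y)$.
\end{algo}

For the last routine, define the trilinear form
\[
\cA_R(w,u,v)=\sum_{i\in R}w_i\ip{x_i}u\ip{x_i}v .
\]

\begin{algo}[$\Split(F,R)$, for $F\in\R^{n\times q}$]
Let $\delta=10^{-5}$, and start with zero matrices $\Theta_1\in\R^{q\times q}$ and $\Theta_2\in\R^{d\times d}$. Repeat the following steps $\lceil\delta^{-1}\log(q+d)\rceil$ times, then return $R$.
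\begin{enumerate}
\item Let $\Lambda_1\oplus\Lambda_2$ be $\exp(\Theta_1\oplus\Theta_2)$ scaled to have trace one. For $a=0,1,\dots$, let $\Pi_a$ and $\Gamma_a=P_{E_a}$ be the spectral projectors of $\Lambda_1$ and $\Lambda_2$ for $(2^{-a},\infty)$, with ranks $\mu_a$ and $r_a$. Stop when both are the identity.
\item For each $a$ with $\mu_a>0$, set $R\leftarrow\Clean(M^a,\kappa(\mu_a+r_a)/\mu_a,R)$, where
\[
M^a_{ij}=\frac{(F\Pi_aF^T)_{ij}(K_{E_a})_{ij}}{\theta_i\theta_j},\qquad \theta_i^2=(F\Pi_aF^T)_{ii}+\frac{\mu_a}n .
\]
\item Let $T(y,u,v)=\cA_R(Fy,u,v)$, $T_1(y,u,v)=\sum_{a\ge1}T((\Pi_a-\Pi_{a-1})y,\Gamma_au,v)$ and $T_2=T-T_1$. Define $Q_1,Q_2$ by $y^TQ_1y=\|T_1(y,\cdot,\cdot)\|_F^2$ and $u^TQ_2u=\|T_2(\cdot,u,\cdot)\|_F^2$. Let $P_1,P_2$ be their spectral projectors for $(128\kappa/\delta,\infty)$. Add $P_1$ to $\Theta_1$ and $P_2$ to $\Theta_2$.
\end{enumerate}
\end{algo}

The contaminated points inflate the variance in a direction $v$ exactly when $\cA_R(\mathbf 1_B,v,v)$ is large, so $\Refine$ aims to bound $\cA_R$ on all sufficiently spread vectors $w$. Its starting point is the identity
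\begin{equation}\label{eq:key}
\Big\|\sum_iw_i\ip{x_i}ux_i\Big\|^2=\ip{wu^T}{\cK(wu^T)}+\sum_iw_i^2\ip{x_i}u^2\|x_i\|^2 .
\end{equation}
When $n\le d^2$, the uncontaminated part of $\cK$ has norm $\tO(d\sqrt n)$, apart from about $\sqrt n$ exceptional directions in $\R^n$. Harmful contamination creates an eigenvalue of order $n/\eps$. These two scales separate when $n\gg\eps^2d^2$. Although $\cK$ acts on $nd$ dimensions, applying it costs only $O(n^2d^{\omega-2})$.

Two difficulties remain. First, the exceptional directions are unknown, and for a general subgaussian distribution they can carry very large eigenvalues. We find them with $\Deflate$ and bound $\cA_R$ on them with $\Split$. Second, the initial $H$ can exceed $\Sigma$ by an arbitrary factor, and each call to $\Refine$ is only guaranteed to shrink this excess by a constant factor. Step 1(c) of $\alg$ therefore halves the \emph{number} of directions in which $H$ is too large.

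\section{Properties of a good dataset}\label{sec:good}

Fix a large constant $C_0$ and a large factor $L_0$ of the form $L$. The first property is standard.

\begin{definition}[Operator norm resilience]
A family $\{z_i\}_{i\in I}$ is \emph{resilient} if, for every $J\subseteq I$,
\[
\Big\|\frac1{|I|}\sum_{i\in I}z_iz_i^T-I_d\Big\|\le C_0\sigma^2\sqrt{\frac{d+\ell}{|I|}},\qquad
\Big\|\sum_{i\in J}z_iz_i^T\Big\|\le C_0\sigma^2\Big(d+\ell+|J|\log\frac{e|I|}{|J|}\Big).
\]
\end{definition}

We often use $|J|\log(e|I|/|J|)\le2\sqrt{|I||J|}$. The second property says that $z_iz_i^T$ is a bounded matrix plus a part that behaves as it would for Gaussians.

\begin{definition}[Decomposability]
Let $\nu_r=\min\{L_0(n+rd),\ C_0\sigma^4n+L_0d^2\}$. A half is \emph{decomposable} if $z_iz_i^T=A_i+D_i$ with $\|D_i\|\le C_0\sigma^2$, and every subspace $E$ of dimension $r$ has a set $J_E$ of at most $d$ indices such that
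\[
\Big\|\sum_{i\notin J_E}w_iP_EA_i\Big\|_F^2\le\nu_r\|w\|^2\qquad\text{for all }w\in\R^n.
\]
\end{definition}

Call a quadratic form on $\R^{n\times q}$, or the symmetric operator that defines it, \emph{$(\kappa',J,m')$-tame} if there is a subspace $V\subseteq\R^n$ of dimension at most $m'$ with the following property. Whenever the rows of $U$ in $J$ vanish and its columns are orthogonal to $V$, the form has absolute value at most $\kappa'\|U\|_F^2$.

\begin{definition}[Bounded cross terms]
For a symmetric matrix $W$, let
\[
\chi_W(U)=\sum_{i\ne j}(z_i^TWz_j)\ip{u_i}{z_j}\ip{u_j}{z_i}.
\]
A half has \emph{bounded cross terms for $W$} if $\|W\|\le2$ and $\chi_W$ is $(L_0nd/m,\emptyset,m)$-tame.
\end{definition}

For a subsample $I$, put $H_I=\frac1{n_0}\sum_{i\in I}Z_iZ_i^T$ and $W_I=\Sigma^{1/2}H_I^\dag\Sigma^{1/2}$.

\begin{definition}[Good dataset]
The dataset is \emph{good} if
\begin{enumerate}
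\item both halves are resilient and decomposable;
\item every subsample $I$ drawn by $\alg$ is resilient and has $0.99n_0\le|I|\le1.01n_0$; and
\item for every such $I$, the half not containing $I$ has bounded cross terms for $W_I$.
\end{enumerate}
\end{definition}

The order in which $\alg$ visits the halves is fixed in advance. Goodness therefore depends only on the uncontaminated data and the subsamples.

\section{Analysis of \texorpdfstring{$\alg$}{ALG} on contaminated good data}\label{sec:analysis}

\begin{theorem}\label{thm:main}
For sufficiently large $C$ and $L$, let
\[
\alpha=\begin{cases}L\big(\sqrt\eps+(\eps^2d^2/n)^{1/4}+\sqrt{d/n}\big)&\text{in version I},\\ C\sigma^2\sqrt\eps+L\sqrt{d/n}&\text{in version II}.\end{cases}
\]
Suppose $\alpha\le1$, and in version II suppose also that $n\ge Ld^2$. Outside an event of probability $n^{-5}$, if the dataset is good then $\alg$ has relative error $\alpha$ and runs in time $\tO(n^2d^{\omega-2})$ in version I or $\tO(n^\omega)$ in version II.
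\end{theorem}

We assume these hypotheses throughout the section. They imply $n\ge Ld$ and $\eps d\le2m$. In particular $s_0\le Lm$, and every operator formed inside $\Refine$ has norm $n^{O(1)}$.

\subsection{Analysis of one iteration}\label{sec:one}

\begin{proposition}\label{prop:refine}
Fix a constant $c_0>0$, and take $C$ and $L$ in Theorem~\ref{thm:main} large in terms of $c_0$. Suppose a half is resilient and decomposable and has bounded cross terms for $W_0$. Suppose that $H\succeq\Sigma/2$ and that $\Sigma^{1/2}H^\dag\Sigma^{1/2}-W_0$ has rank at most $6s_0$. With high probability, $\Refine(H)$ meets the time bound of Theorem~\ref{thm:main} and returns $R$ such that
\[
|G\setminus R|\le C(s+\ell),\qquad X_iX_i^T\preceq bH\ \text{ for }i\in R,\qquad \frac1n\sum_{i\in R\cap B}X_iX_i^T\preceq c_0\alpha H .
\]
The constant in the first bound does not depend on $c_0$.
\end{proposition}

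We first state four lemmas, all under the hypotheses of the proposition. Their proofs are in Appendix~\ref{app:one}. The first says that every operator the algorithm examines is tame.

\begin{lemma}\label{lem:tame}
In each statement below, $J$ consists of $B$ and at most $d$ further indices, which may depend on the operator.
\begin{enumerate}
\item In version I, $\cK$ is $(\kappa,J,2m)$-tame, and so is $K_E$ whenever $\dim E\le\bar m$.
\item If $\|F\|\le1$, and $q\le\bar m$ in version I, then each $M^a$ in $\Split$ is $(\kappa(\mu_a+r_a)/\mu_a,J,0)$-tame.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:clean}
Let $M$ be $(\kappa',J,0)$-tame, with $\kappa'\ge1$. With high probability, all scores in $\Clean$ are within a factor $2$ of their means. As long as this holds, each deleted index lies in $J$ with conditional probability at least $2^{-10}$, and $\Clean$ returns in time $\tO(n^2)$ a set $R'$ with $\|M_{R'}\|\le16\kappa'$.
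\end{lemma}

\begin{lemma}\label{lem:deflate}
In version I, let $\cM$ be $(\kappa,J,2m)$-tame, with $|J|\le t$ and $q=\tO(d)$. Then $\Deflate(\cM,R)$ applies $\cM$ at most $\tO(1)$ times and uses $\tO(n^2d^{\omega-2})$ further operations. Its output $(R',F,E)$ satisfies $|R\setminus R'|\le C\ell^2t$, $\dim E\le\bar m$ and $\|F\|\le1$. The rows of $F\in\R^{n\times\bar m}$ vanish outside $R'$ and have squared norm at most $2p$. With high probability, for all $w$ supported on $R'$ and all $u\perp E$,
\[
|\ip U{\cM U}|\le4\kappa\|w\|^2\|u\|^2,\qquad\text{where }U=(w-FF^Tw)u^T .
\]
\end{lemma}

To measure progress, let $\cW=\{w:\|w\|\le1,\ \|w\|_\infty\le\sqrt p\}$ and define
\[
N_R(v)=\max_{w\in\cW}\cA_R(w,v,v),\qquad N_R^*=\max_{\|v\|\le1}N_R(v).
\]
For $w\in\cW$ and $R'\subseteq R$, we have
\begin{equation}\label{eq:N}
|\cA_R(w,u,v)|\le\sqrt{N_R(u)N_R(v)},\qquad N_{R'}(v)^2+N_{R\setminus R'}(v)^2\le N_R(v)^2 .
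\end{equation}
The first inequality is Cauchy--Schwarz. The second holds because $w\cos\phi+w'\sin\phi\in\cW$ whenever $w,w'\in\cW$ have disjoint supports.

\begin{lemma}\label{lem:split}
Let $F$ be as in Lemma~\ref{lem:tame}, with $q\le n$ and squared row norms at most $2p$. With high probability, $\Split(F,R)$ meets the time bound of Theorem~\ref{thm:main} and returns $R'$ such that, for all $y,u,v$ of norm at most one,
\[
|\cA_R(Fy,u,v)|\le C\sqrt\kappa+\tfrac1{20}N_R^*+\sqrt{2N_R^*N_{R\setminus R'}(v)} .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:refine}]
Resilience and $H\succeq\Sigma/2$ give $G\subseteq R_0$. The second claim is immediate from the definition of $R_0$.

\emph{Progress in one sweep.} Suppose a sweep turns $R$ into $R'$, and write $N^*=N_R^*$. We claim that every unit vector $v$ satisfies
\begin{equation}\label{eq:sweep}
N_{R'}(v)\le C\sqrt\kappa+3(\sqrt\kappa N^*)^{1/2}+\tfrac1{10}N^*+3\sqrt{N^*N_{R\setminus R'}(v)} .
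\end{equation}
Choose $w\in\cW$ supported on $R'$ with $N_{R'}(v)=\cA_R(w,v,v)$. In version II, the claim follows from Lemma~\ref{lem:split} with $y=w$.

In version I, put $u_1=P_{E^\perp}v$, $u_2=P_Ev$ and $w^{(j)}=w-F_jF_j^Tw$. Each $w^{(j)}$ is supported on $R$ and lies in $3\cW$, and
\[
\cA_R(w,v,v)=\sum_{j=1}^2\Big(\cA_R(w^{(j)},u_j,v)+\cA_R(F_jF_j^Tw,u_j,v)\Big).
\]
By \eqref{eq:key}, Lemma~\ref{lem:deflate} and $b^2p\le Lmd\le\kappa$,
\[
\cA_R(w^{(1)},u_1,v)^2\le4\kappa+9b\sqrt p\,N^*\le4\kappa+9\sqrt\kappa N^* .
\]
Since $\dim E'\le\bar m$, some unit vector of $\R^{\bar m+1}$ is orthogonal to $E'$. Lemma~\ref{lem:deflate} and \eqref{eq:forms} therefore give $\cA_R(w^{(2)},u_2,v)^2\le(w^{(2)})^TK_Ew^{(2)}\le4\kappa$. Lemma~\ref{lem:split} bounds the two remaining terms, which proves \eqref{eq:sweep}.

Suppose $N^*\ge C'\sqrt\kappa$ for a large constant $C'$. Then the first three terms in \eqref{eq:sweep} sum to at most $N^*/4$. So each $v$ has either $N_{R'}(v)\le N^*/2$ or $N_{R\setminus R'}(v)\ge N^*/144$. By \eqref{eq:N}, in both cases $N_{R'}(v)\le(1-c)N^*$. Initially $N^*\le b\sqrt n$, so after $C\ell$ sweeps $N_R^*\le C'\sqrt\kappa$. Taking $w$ proportional to $\mathbf 1_B$ gives
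\begin{equation}\label{eq:badR}
\Big\|\sum_{i\in R\cap B}x_ix_i^T\Big\|\le C(\sqrt s+p^{-1/2})\sqrt\kappa .
\end{equation}

\emph{The size of $S$.} Consider a sequence of calls to $\Clean$ in which at most $a$ deletions can land in the respective sets $J$. By Lemma~\ref{lem:clean} and Azuma's inequality, the sequence makes at most $C(a+\ell)$ deletions with high probability. There are $O(\ell^3)$ calls in the sweeps. In version II they act on nested sets, so $a\le s+Ld$ and $|S|\le Cs+Ld$. In version I, adding the deletions of $\Deflate$ gives $|S|\le Lt$.

\emph{The last step.} By resilience, $(\X\X^T)_S$ is $(\kappa_S,B,0)$-tame. The last call to $\Clean$ thus deletes at most $C(s+\ell)$ indices, which is the first claim. The points of $S$ that it keeps satisfy $\|\sum x_ix_i^T\|\le16\kappa_S$.

Add this bound to \eqref{eq:badR} and divide by $n$. In version II the result is at most $C\sigma^2\sqrt\eps+L\sqrt{d/n}$. In version I, since $m\ge\sqrt d/2$, it is at most $L(\sqrt{\eps d/m}+\sqrt{d/n})$, and $d/m\le1+2d/\sqrt n$. Undoing the whitening gives the third claim. The runtime follows from Lemmas~\ref{lem:clean}--\ref{lem:split}.
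\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Write $H=H_G+H_B$ for the contributions of $I'\cap G$ and $I'\cap B$. We maintain the invariant
\begin{equation}\label{eq:inv}
|I'\cap B|\le s_0,\qquad |I\setminus(I'\cap G)|\le5s_0 .
\end{equation}
Since $\sigma^2\sqrt\eps$ is small, resilience of $I$ shows that $0.9\Sigma\preceq H_I\preceq1.1\Sigma$ and that any $5s_0$ terms of $H_I$ sum to at most $0.01\Sigma$. Hence \eqref{eq:inv} implies $\Sigma/2\preceq H_G\preceq2\Sigma$. It also implies that
\[
\Sigma^{1/2}H^\dag\Sigma^{1/2}-W_I=\Sigma^{1/2}H^\dag(H_I-H)H_I^\dag\Sigma^{1/2}
\]
has rank at most $6s_0$. So Proposition~\ref{prop:refine} applies whenever \eqref{eq:inv} holds.

\paragraph{Step 1(b).} The fresh subsample is independent of $R$. By Proposition~\ref{prop:refine} and a Chernoff bound, $|I\setminus(I'\cap G)|\le s_0$ with high probability, and the same is true of the initial subsample. This gives \eqref{eq:inv}. Let $H_{\rm prev}$ be the input to $\Refine$. Applying Lemma~\ref{lem:ros} to the whitened points of $R\cap B$ gives, with high probability,
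\[
H_B\preceq C(c_0+b\ell/n_0)H_{\rm prev}\preceq0.01H_{\rm prev}
\]
for small enough $c_0$. Thus $H\preceq2\Sigma+0.01H_{\rm prev}$. After $C\ell$ repetitions, $H_B\preceq0.03\Sigma+\frac\gamma4H_{\rm old}$.

\paragraph{Step 1(c).} We have $0\preceq\Pi'\preceq\Pi$, and $\Pi$ is the projector onto $\Col(Y)$. Let $r=\tr(\Pi-\Pi')$. While \eqref{eq:inv} holds, any set $J\subseteq I'\cap G$ of size at most $s_0$ has $\|\Pi_J\|\le0.02$, and so
\[
\sum_{i\in J}\pi_i=\tr\big(\Pi P_{\R^J}\Pi(\Pi-\Pi')\big)\le0.02\,r .
\]
Each deletion therefore lands in $B$ with probability at least $1/2$. With high probability there are at most $4s_0$ deletions, so \eqref{eq:inv} persists.

Let $\iota(H)$ be the number of positive eigenvalues of $H-4\Sigma$. We bound $\iota(H)$ at the end of the step. For $y=Yv$,
\[
y^T(\Pi-\Pi')y=\min_{v'}\big\{\|y-Yv'\|^2+\gamma v'^TH_{\rm old}v'\big\}\le\gamma v^TH_{\rm old}v .
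\]
On a subspace of codimension $\iota(H_{\rm old})$, the right side is at most $4\gamma v^T\Sigma v\le8\gamma\|y\|^2$. Hence
\[
r\le\iota(H_{\rm old})+8\gamma d=\iota(H_{\rm old})+\tfrac14 .
\]
By step 1(b), $H_B\preceq\frac14(H+\gamma H_{\rm old})$, that is, $\|\Pi'_{I'\cap B}\|\le1/4$. The stopping rule gives $\tr(\Pi-\Pi')_{I'\cap B}\le r/16$. So $\Pi_{I'\cap B}$ has at most $r/4$ eigenvalues above $1/2$. Equivalently, $2H_B-H$ has at most $r/4$ positive eigenvalues. Since $H-4\Sigma\preceq H-2H_G=2H_B-H$, we get $\iota(H)\le r/4$. Because $\iota$ is an integer, $\iota(H)\le\iota(H_{\rm old})/2$.

\paragraph{The output.} After step 1 we have $\iota(H)=0$, so $H\preceq4\Sigma$. The contaminated points then contribute at most $4c_0\alpha\Sigma$ to the output. The rest of the output is the uncontaminated sample covariance of one half with at most $C(s+\ell)$ terms missing. By resilience, it has relative error $C\sigma^2(\sqrt\eps+\sqrt{(d+\ell)/n})\le\alpha/2$.

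\paragraph{Runtime.} There are $O(\ell^2)$ calls to $\Refine$. In step 1(c), we compute $\Pi$ and $\Pi'$ once, in time $\tO(d^\omega)$. By the Sherman--Morrison formula, deleting $i$ adds $\Pi e_ie_i^T\Pi/(1-\Pi_{ii})$ to the remaining block of $\Pi$, and it adds nothing if $\Pi_{ii}=1$. The same holds for $\Pi'$. We store these rank-one corrections and compute only the diagonal and the column of the deleted index. The total cost is $\tO(n_0s_0^2)=\tO(dm^2)=\tO(nd)$. A union bound over the $\tO(1)$ failure events completes the proof. \qed

\section{Performance of \texorpdfstring{$\alg$}{ALG} on hypercontractive subgaussian data}\label{sec:subg}

It remains to show that subgaussian data are good. We prove the next lemma in Appendix~\ref{app:subg}.

\begin{lemma}\label{lem:good}
If $P$ satisfies Definition~\ref{def:subg} and $n\ge Ld$, then the dataset is good with high probability.
\end{lemma}

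\begin{corollary}[Formal version of Theorem~\ref{thm:informal}]
Let $P$ satisfy Definition~\ref{def:subg}. Under the hypotheses of Theorem~\ref{thm:main}, its error and runtime bounds hold with probability at least $1-n^{-4}$. In particular, there are universal constants $c,C$ such that, whenever
\[
\eps\le c\sigma^{-4}\qquad\text{and}\qquad n\ge(C\sigma\log n)^C(d+\eps^2d^2),
\]
$\alg$ achieves relative error $1/2$ in time $\tO(n^\omega)$ with this probability. If also $\eps\le(C\sigma\log n)^{-C}$, the time is $\tO(n^2d^{\omega-2})$.
\end{corollary}

\begin{proof}
The first statement combines Theorem~\ref{thm:main} and Lemma~\ref{lem:good}. For the rest, fix the factor $L$ of Theorem~\ref{thm:main}. If $L\sqrt\eps\le1/4$, use version I. Otherwise $\eps^2d^2\ge d^2/(4L)^4$, so the assumed sample size exceeds $Ld^2$, and we use version II.
\end{proof}

\appendix

\section{Helper lemmas}

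\subsection{Basic lemmas}

\begin{lemma}[Matrix Rosenthal inequality; {\citealp[Theorem A.1]{CGT}}]\label{lem:ros}
For independent positive semidefinite $D\times D$ matrices $S_i$ and $q\ge1$,
\[
\Big\|\,\big\|\textstyle\sum_iS_i\big\|\,\Big\|_{L^q}\le2\big\|\sum_i\E S_i\big\|+C(q+\log D)\,\big\|\max_i\|S_i\|\big\|_{L^q}.
\]
\end{lemma}

We use this with $q=20\ell$. A random variable then exceeds $e$ times its $L^q$ norm with probability at most $n^{-20}$, and a maximum of $n^{O(1)}$ variables costs only a constant factor in $L^q$.

\begin{lemma}\label{lem:contract}
For matrices $M_i$ and vectors $u_i$, the sum $\sum_{i,j}u_i^TM_j^TWM_iu_j$ depends only on $W$ and $T=\sum_iM_i\otimes u_i$. Its absolute value is at most $\|W\|\|T\|_F^2$. The same holds with expectations in place of sums.
\end{lemma}

\begin{proof}
The sum equals $\sum_{a,a',b,c}W_{aa'}T_{abc}T_{a'cb}$. Apply Cauchy--Schwarz.
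\end{proof}

\begin{lemma}\label{lem:potential}
Let $\cM$ be symmetric, $\cS'\subseteq\cS$, and $4^h\ge2\dim\cS$. Put $\Phi=\tr\cM_\cS^{2h}$, and let $U=\cM_\cS^h\Xi$ with $\Xi$ standard Gaussian, so that $\E\|U\|^2=\Phi$.
\begin{enumerate}
\item We have $\tr\cM_{\cS'}^{2h}\le\E\|P_{\cS'}U\|^2$.
\item If $\|\cM_{\cS'}\|\le\|\cM_\cS\|/4$, then $\E\|U-P_{\cS'}U\|^2\ge\Phi/128$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, sum Jensen's inequality $\ip e{\cM_\cS e}^{2h}\le\ip e{\cM_\cS^{2h}e}$ over an eigenbasis of $\cM_{\cS'}$ in $\cS'$.

For the second, let $\lambda=\|\cM_\cS\|>0$. Let $e$ be a unit eigenvector of $\cM_\cS$ whose eigenvalue has modulus at least $\lambda/2$, and let $e'=P_{\cS'}e$. Then
\[
\lambda/2\le|\ip{e'}{\cM_\cS e'}|+|\ip{e+e'}{\cM_\cS(e-e')}|\le\lambda/4+2\lambda\|e-e'\| ,
\]
so $\|e-e'\|^2\ge1/64$. The other eigenvalues contribute at most $4^{-h}\lambda^{2h}\dim\cS\le\Phi/2$ to $\Phi$.
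\end{proof}

\subsection{Sketching a Gaussian matrix}

A single sample of a Gaussian matrix need not reveal its typical column space. For example, $gv^T$ with $v$ fixed has rank one. In that example, however, the sample reveals the row space. The next lemma shows that one of the two always happens.

\begin{lemma}\label{lem:sketch}
Let $U,U'$ be i.i.d.\ matrices with centered jointly Gaussian entries and $\E\|U\|_F^2=1$. Suppose $\E\|P_VU\|_F^2\ge\beta$ for a subspace $V$ of dimension at most $m'$. Let $\Omega,\Omega'$ be independent standard Gaussian matrices with $k\ge32m'/\beta^2$ columns. Then
\[
\E\|P_{\Col(U\Omega)}U'\|_F^2+\E\|U'P_{\Col(U^T\Omega')}\|_F^2\ge\beta/16 .
\]
\end{lemma}

\begin{proof}
Put $\tau=\beta/(2m')$, $P=UU^T(\tau I+UU^T)^{-1}$ and $Q=U^TU(\tau I+U^TU)^{-1}$. Their eigenvalues are $p_a=\sigma_a^2/(\tau+\sigma_a^2)$, where the $\sigma_a$ are the singular values of $U$, padded with zeros. Since $p_a\sigma_a^2\ge\sigma_a^2-\tau$, summing over the largest $m'$ singular values gives $\E\ip U{PU}\ge\beta-m'\tau=\beta/2$.

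The derivative of $U\mapsto PU$ in the direction $U'$ is
\[
U'-(I-P)U'(I-Q)+OU'^TO,\qquad O=(I-P)U/\sqrt\tau .
\]
In the singular bases of $U$, the matrix $O$ is diagonal, with entries $o_a$ satisfying $o_a^2=p_a(1-p_a)$. The inner product of the derivative with $U'$ is therefore at most
\[
\sum_{a,b}(p_a+p_b)U_{ab}'^2+\sum_{a,b}o_ao_bU'_{ab}U'_{ba}\le2\ip P{U'U'^T}+\ip Q{U'^TU'} .
\]
By Gaussian integration by parts, the expectation of that inner product is $\E\ip U{PU}$. Hence $\psi(U)=\ip P{\E U'U'^T}+\ip Q{\E U'^TU'}$ has mean at least $\beta/4$. We have $\psi\le2$, and the event $\mathcal E=\{\|U\|_F^2\le k\tau\}$ fails with probability at most $\beta/16$. So $\E[\psi\mathbf 1_{\mathcal E}]\ge\beta/8$.

It remains to show that $\E_\Omega P_{\Col(U\Omega)}\succeq P/2$ on $\mathcal E$; the statement for $Q$ is symmetric. By sign symmetry, this expectation is diagonal in the singular basis. Let $\omega_a$ be row $a$ of $\Omega$ in that basis, and let $y=U\Omega\omega_a\in\Col(U\Omega)$. By Cauchy--Schwarz,
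\[
\E_\Omega\|P_{\Col(U\Omega)}e_a\|^2\ge\frac{(\E_\Omega\ip{e_a}y)^2}{\E_\Omega\|y\|^2}=\frac{k\sigma_a^2}{(k+1)\sigma_a^2+\|U\|_F^2}\ge\frac{p_a}2.\qedhere
\]
\end{proof}

\subsection{Decomposing a subgaussian vector}

We use the following theorem of \citet{vH}. If $z\in\R^d$ is centered and $\sigma^2$-subgaussian, then $\E f(z)\le\E f(C\sigma g)$ for every convex $f$, where $g$ is standard Gaussian.

\begin{lemma}\label{lem:decomp}
For such $z$ there are $\beta\le C\sigma$ and a coupling with $g$ such that
\[
zz^T=A+D,\qquad A=\beta^2\,\E[gg^T-I\mid z],\qquad 0\preceq D\preceq\beta^2I .
\]
\end{lemma}

\begin{proof}
Choose $\beta$ so that $y=z/\beta$ satisfies $\E f(2y)\le\E f(g)$ for all convex $f$. It suffices to find a coupling with $\E[g\mid y]=y$ and $\operatorname{Cov}(g\mid y)\preceq I$, since then $D=\beta^2(I-\operatorname{Cov}(g\mid y))$.

Suppose first that $y$ takes finitely many values $y_j$, with probabilities $q_j>0$. For affine functions $f_j$ on $\R^d$, consider
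\[
\Psi=\E\log\sum_jq_je^{f_j(g)}-\sum_jq_jf_j(y_j).
\]
Adding a common affine function to all the $f_j$ leaves $\Psi$ unchanged, so we may assume $\sum_jq_jf_j=0$. Then $f=\max_jf_j$ is nonnegative and convex, and
\[
\sum_jq_jf_j(y_j)=\tfrac12\sum_jq_jf_j(2y_j)\le\tfrac12\E f(g).
\]
Thus $\Psi\ge\frac12\E f(g)+\log\min_jq_j$. The quantity $\E f(g)$ is continuous and positively homogeneous in $(f_j)$, and it vanishes only when all $f_j=0$. So $\Psi$ attains its minimum.

At a minimizer, the functions $\pi_j=q_je^{f_j}/\sum_iq_ie^{f_i}$ satisfy $\E\pi_j(g)=q_j$ and $\E[g\pi_j(g)]=q_jy_j$. Given $g$, set $y=y_j$ with probability $\pi_j(g)$. Then $y$ has the right law and $\E[g\mid y]=y$. Each $\pi_j$ is log-concave. A law with a log-concave density relative to the standard Gaussian has covariance at most $I$ \citep{BL}, so $\operatorname{Cov}(g\mid y)\preceq I$.

For general $y$, apply this to conditional expectations of $y$ on finite partitions that converge to $y$, and take a weak limit of the couplings. For bounded continuous $\varphi\ge0$, the relations $\E[\varphi(y)(g-y)]=0$ and $\E[\varphi(y)((g-y)(g-y)^T-I)]\preceq0$ pass to the limit, because fourth moments are uniformly bounded.
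\end{proof}

By Jensen's inequality, $A$ inherits the usual bounds for Gaussian quadratic forms. For every matrix $Q$,
\begin{equation}\label{eq:HW}
\|\ip AQ\|_{L^q}\le Cq\sigma^2\|Q\|_F,\qquad
\E e^{\ip AQ}\le e^{C\sigma^4\|Q\|_F^2}\quad\text{if }\sigma^2\|Q\|\le c .
\end{equation}

\section{Proofs for Section~\ref{sec:one}}\label{app:one}

\subsection{Proof of Lemma~\ref{lem:tame}}

For $i\in G$ we have $x_i=Oz_i$, where $O=M\Sigma^{1/2}$. Put $W=O^TO=\Sigma^{1/2}H^\dag\Sigma^{1/2}\preceq2I$. For a subspace $E$, let $\tilde E=O^TE$. Then
\begin{equation}\label{eq:transfer}
P_Ex_ix_i^T=P_EO\,(P_{\tilde E}z_iz_i^T)\,O^T\qquad(i\in G).
\end{equation}
So bounds on squared Frobenius norms pass from the $z_i$ to the $x_i$ at the cost of a factor $4$.

\emph{The matrix $K_E$.} Let $E_*$ be any subspace of dimension at most $r$. The form $w\mapsto\|\sum_iw_iP_{E_*}D_i\|_F^2$ has trace at most $C\sigma^4nr$. It is therefore at most $C\sigma^4(nr/m)\|w\|^2$ on the orthogonal complement of its top $m$ eigenvectors. By decomposability,
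\begin{equation}\label{eq:eta}
w\mapsto\Big\|\sum_iw_iP_{E_*}z_iz_i^T\Big\|_F^2\ \text{ is }(\eta_r,J_{E_*},m)\text{-tame},\qquad \eta_r=2\nu_r+C\sigma^4nr/m .
\end{equation}
Decomposability with $w=e_i$ also gives $\|P_{E_*}z_iz_i^T\|_F^2\le\eta_r$ for $i\notin J_{E_*}$. For $r\le Lm$ we have $\eta_r\le L(n+md)\le Lnd/m$. Taking $E_*=\tilde E$ proves the claim for $K_E$.

\emph{The operator $\cK$.} If the rows of $U$ in $B$ vanish, then
\[
\ip U{\cK U}=\chi_W(UO)=\chi_{W_0}(UO)+\chi_\Delta(UO),\qquad\Delta=W-W_0 .
\]
Multiplying by $O$ on the right preserves vanishing rows and orthogonality of the columns to a subspace. The form $\chi_{W_0}$ is tame by hypothesis.

Let $E_*=\Col(\Delta)$, which has dimension $r\le6s_0\le Lm$. Apply Lemma~\ref{lem:contract} with $M_i=P_{E_*}z_iz_i^T$, and apply \eqref{eq:eta} to each column. This bounds the sum defining $\chi_\Delta$ with the terms $i=j$ included. Each of those terms is at most $\|\Delta\|\eta_r\|u_i\|^2$ in absolute value when $i\notin J_{E_*}$. Since $\|\Delta\|\le4$, the form $\chi_\Delta$ is $(8\eta_r,J_{E_*},m)$-tame. The claim follows for large enough $L_1$.

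\emph{The matrices $M^a$.} Drop the index $a$. Let $f_i$ be row $i$ of $F$, and put $v_i=\Pi f_i/\theta_i$. Then $\|v_i\|\le1$ and $\|\sum_iv_iv_i^T\|\le n/\mu$. For $w$ vanishing on $B\cup J_{\tilde E}$, \eqref{eq:transfer} gives
\begin{align*}
w^TM^aw=\Big\|\sum_iw_iv_i\otimes P_Ex_ix_i^T\Big\|_F^2
&\le8\Big\|\sum_iw_iv_i\otimes P_{\tilde E}A_i\Big\|_F^2+8\Big\|\sum_iw_iv_i\otimes P_{\tilde E}D_i\Big\|_F^2\\
&\le C\big(\nu_r+\sigma^4nr/\mu\big)\|w\|^2 .
\end{align*}
For the first term we applied decomposability to each coordinate of the $v_i$. For the second we used the bound on $\|\sum_iv_iv_i^T\|$. In version I, $\mu\nu_r\le L_0(n\mu+\bar mdr)\le L(nd/m)(\mu+r)$. In version II, $\nu_r\le C\sigma^4n$. In both cases the claim follows from the choice of $\kappa$. \qed

\subsection{Proof of Lemma~\ref{lem:clean}}

Let $\rho_i=(M_R^{2h})_{ii}$ and $\Phi=\sum_i\rho_i$. By chi-square concentration, $\rho_i/2\le\tau_i\le2\rho_i$ for all $i$ with high probability. If the routine stops, then $\Phi\le2(8\kappa')^{2h}$, so $\|M_R\|\le16\kappa'$.

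Otherwise $\|M_R\|>4\kappa'$, because $4^h\ge2n$. Lemma~\ref{lem:potential} with $\cS=\R^R$ and $\cS'=\R^{R\setminus J}$ gives $\sum_{i\in J\cap R}\rho_i\ge\Phi/128$, and hence $\sum_{i\in J\cap R}\tau_i\ge2^{-9}\tau$. Before each deletion, the remaining indices of $J$ therefore carry score at least $2^{-10}\tau$. The deleted indices carry at least $2^{-12}\Phi$ of $\sum_i\rho_i$. By the first part of Lemma~\ref{lem:potential}, $\Phi$ shrinks by a factor $1-2^{-12}$. Since initially $\Phi\le n^{O(h)}$, there are $O(\ell^2)$ rounds, each of cost $\tO(n^2)$. \qed

\subsection{Proof of Lemma~\ref{lem:deflate}}

The subspaces $\cS$ are nested and decreasing. In each round, $U$ vanishes on the unused auxiliary coordinates.

\emph{Deletions and runtime.} Step 3 deletes at most $Ct$ indices per round. For step 4, track $\det(Y^TY)$. The used auxiliary rows of $Y$ form a triangular matrix with unit diagonal, so the determinant is always at least $1$. Step 2 multiplies it by at most $2^k$. Zeroing a row of leverage above $p$ multiplies it by at most $1-p$, and can only increase the leverage of the other rows. So step 4 deletes at most $\bar m/p\le C\ell^2t$ indices in total.

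Suppose one pass of step 4 deletes the set $J'$. If $\|(P_{\Col(Y)})_{J'}\|\le1/2$, the remaining leverages at most double, and the loop ends. Otherwise the determinant at least halves. Thus there are at most $2\bar m$ passes, of total cost $O(n\bar m^\omega)=\tO(n^2d^{\omega-2})$. The remaining work consists of $\tO(1)$ matrix products and orthonormalizations within the same bound. The stated properties of $F$ and $E$ hold by construction.

\emph{Locating the large eigenvectors.} Consider a round that starts with $\|\cM_\cS\|>4\kappa$, and condition on the past. Let $\Phi=\tr\cM_\cS^{2h}$, let $V$ be the subspace in the definition of tameness, and put $\cN=P_\cL(\R^{J\cap R}+V)$. Vectors of $\cL$ orthogonal to $\cN$ vanish on $J$ and are orthogonal to $V$. So Lemma~\ref{lem:potential} gives $\E\|P_\cN U\|_F^2\ge\Phi/128$.

By step 4 of the previous round, $(P_{\Col(Y)})_{J\cap R}$ has trace at most $2pt=2m$. Hence $\|P_\cL y\|^2\ge\|y\|^2/2$ on a subspace $\mathcal J\subseteq\R^{J\cap R}$ of codimension at most $4m$. Let $\cN_1=P_\cL\mathcal J$, and let $\cN_2$ be its orthogonal complement in $\cN$, so that $\dim\cN_2\le6m$. For $w\in\cL$,
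\[
\|P_{\cN_1}w\|^2=\sup_{y\in\mathcal J}\frac{\ip yw^2}{\|P_\cL y\|^2}\le2\sum_{i\in J}w_i^2 .
\]
Therefore at least one of the following holds:
\[
\text{(i) }\ \sum_{i\in J}\E\|u_i\|^2\ge\Phi/512,\qquad\qquad\text{(ii) }\ \E\|P_{\cN_2}U\|_F^2\ge\Phi/256 .
\]

\emph{Progress.} Let $\cS'$ be the subspace after the round, and let $U'$ be an independent copy of $U$. By Lemma~\ref{lem:potential}, the new potential satisfies $\Phi'\le\E_{U'}\|P_{\cS'}U'\|_F^2$.

In case (i), the indices of $J$ with $\E\|u_i\|^2\ge\Phi/(1024t)$ carry at least $\Phi/1024$. By the Paley--Zygmund inequality, $\|u_i\|^2>\frac12\E\|u_i\|^2$ with probability at least $1/12$. By Markov's inequality, $\|U\|_F^2\le24\Phi$ with probability at least $23/24$. So step 3 deletes each such index with probability at least $1/24$, and $\E\Phi'\le(1-c)\Phi$.

In case (ii), the new $\cL$ is orthogonal to the vectors $y_a+e_a$, and $U'$ vanishes on the coordinates $e_a$. Hence
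\[
\|P_{\cS'}U'\|_F^2\le\|U'\|_F^2-\max\big\{\tfrac12\|P_{\Col(U\Omega)}U'\|_F^2,\ \|U'P_{\Col(U^T\Omega')}\|_F^2\big\}.
\]
Lemma~\ref{lem:sketch} again gives $\E\Phi'\le(1-c)\Phi$.

The norm $\|\cM_\cS\|$ never increases. So the expectation of $\Phi\,\mathbf 1\{\|\cM_\cS\|>4\kappa\}$ shrinks by a factor $1-c$ in each round. This variable starts below $n^{O(h)}$ and is at least $1$ whenever it is nonzero. After $C\ell^2$ rounds, $\|\cM_\cS\|\le4\kappa$ with high probability. Finally, if $w$ is supported on $R'$ and $u\perp E$, then $(P_\cL w)u^T\in\cS$, and the first $n$ coordinates of $P_\cL w$ are $w-FF^Tw$. \qed

\subsection{Proof of Lemma~\ref{lem:split}}

Fix a round. At level $a$ we have $\|\theta\|^2\le2\mu_a$, and later deletions cannot increase $\|M^a_R\|$. By Lemmas~\ref{lem:tame} and~\ref{lem:clean}, after step 2,
\[
\|T(\Pi_a\cdot,\Gamma_a\cdot,\cdot)\|_F^2=\sum_{i,j\in R}\theta_iM^a_{ij}\theta_j\le32\kappa(\mu_a+r_a).
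\]
Note that $T_2(y,u,v)=\sum_aT(\Pi_{a-1}y,(\Gamma_a-\Gamma_{a-1})u,v)$. The level-$a$ terms of $T_1$ and $T_2$ are disjoint blocks of $T(\Pi_a\cdot,\Gamma_a\cdot,\cdot)$, and the eigenvalues that enter at level $a$ are at most $2^{1-a}$. Hence
\[
\ip{\Lambda_1}{Q_1}+\ip{\Lambda_2}{Q_2}\le32\kappa\sum_a2^{1-a}(\mu_a+r_a)\le128\kappa .
\]
It follows that $\ip{\Lambda_1}{P_1}+\ip{\Lambda_2}{P_2}\le\delta$. By the Golden--Thompson inequality and $e^P\preceq I+2P$, each round multiplies $\tr\exp(\Theta_1\oplus\Theta_2)$ by at most $1+2\delta$. So the average of $P_1\oplus P_2$ over all rounds has norm at most $3\delta$.

Given $y$ and $u$, choose a round in which $\|P_1y\|^2+\|P_2u\|^2\le6\delta$, and let $T$ be the tensor of that round. With $y'=y-P_1y$ and $u'=u-P_2u$,
\[
T(y,u,v)=T_1(y',u',v)+T_2(y',u',v)+T(P_1y,u,v)+T(y',P_2u,v).
\]
The first two terms are each at most $\sqrt{128\kappa/\delta}$ in absolute value. Now let $R$ denote the input set. The matrix $F$ maps the unit ball into $\sqrt2\,\cW$. By \eqref{eq:N}, the last two terms are together at most $\sqrt{24\delta}\,N_R^*\le N_R^*/20$. The difference $\cA_R(Fy,u,v)-T(y,u,v)$ is a sum over a subset of $R\setminus R'$. By \eqref{eq:N} again, it is at most $\sqrt{2N_R^*N_{R\setminus R'}(v)}$.

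For the runtime, $\|\Theta_1\oplus\Theta_2\|=O(\ell)$, so there are $O(\ell)$ levels. We never form $T$. After zeroing the rows of $F$ outside the current set, we compute
\begin{align*}
Q_1&=\sum_a(I-\Pi_{a-1})F^T(K_{E_a}-K_{E_{a-1}})F(I-\Pi_{a-1}),\\
Q_2&=\sum_a(I-\Gamma_a)\X^T\big[(F(\Pi_a-\Pi_{a-1})F^T)\circ(\X\X^T)\big]\X(I-\Gamma_a).
\end{align*}
The total cost is $\tO(n^2(q+d)^{\omega-2})$. \qed

\section{Proofs for Section~\ref{sec:subg}}\label{app:subg}

We prove Lemma~\ref{lem:good}. The subsample sizes are controlled by a Chernoff bound. For resilience, we use \citet[Theorem 4.6.1]{Ve}: for a fixed set $J$, with probability at least $1-2e^{-u}$,
\[
\Big\|\sum_{i\in J}(z_iz_i^T-I)\Big\|\le C\sigma^2\big(\sqrt{|J|(d+u)}+d+u\big).
\]
A union bound over $J\subseteq I$ with $u=20\ell+\log\binom{|I|}{|J|}$ gives resilience of each half and each subsample $I$. Then $\|W_I\|\le2$, and $W_I$ is independent of the half not containing $I$. The two lemmas below therefore finish the proof.

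\subsection{Decomposability}

\begin{lemma}
Each half is decomposable with high probability.
\end{lemma}

\begin{proof}
Take $A_i,D_i$ from Lemma~\ref{lem:decomp}. Apply Lemma~\ref{lem:ros} to the matrices $\operatorname{vec}(A_i)\operatorname{vec}(A_i)^T$, using \eqref{eq:HW}. With high probability, $\|\sum_iw_iA_i\|_F^2\le(C\sigma^4n+Ld^2)\|w\|^2$ for all $w$. It remains to prove the bound $L(n+rd)$.

\emph{Flat vectors.} Let $d\le j\le n$ and $1\le\rho\le d$. Fix $w\in\{0,\pm1\}^n$ with at most $j$ nonzero entries, and fix $Q$ of rank at most $\rho$ with $\|Q\|\le1$. Write $A_w=\sum_iw_iA_i$. By \eqref{eq:HW}, with probability at least $1-e^{-u}$,
\[
\ip{A_w}Q\le C\sigma^2(\sqrt{j\rho u}+u).
\]
These matrices $Q$ have an $n^{-3}$-net in Frobenius norm of size $e^{C\rho d\ell}$. Take $u=C(j+\rho d)\ell$ and a union bound over $j$, $\rho$, $w$ and the net. The supremum over all $Q$ is the sum of the $\rho$ largest singular values of $A_w$, and it is at most twice the maximum over the net. Since $j\ge d$, the $\rho$-th singular value of $A_w$ is at most $L(j/\sqrt\rho+\sqrt{jd})$. Summing squares over $\rho\le r$ gives
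\begin{equation}\label{eq:flat}
\|P_EA_w\|_F^2\le Lj(n+rd)\qquad\text{whenever }\dim E=r .
\end{equation}
By convexity, this extends to all $w\in[-1,1]^n$ with at most $j$ nonzero entries.

\emph{General vectors.} By resilience, any $d$ of the $z_i$ satisfy $\|\sum z_iz_i^T\|\le C\sigma^2d\ell$. So $J_E=\{i:\|P_Ez_i\|^2>C\sigma^2r\ell\}$ has fewer than $d$ elements. Let $w$ be a unit vector vanishing on $J_E$. Sort its entries by decreasing magnitude, and cut them into $O(\ell)$ blocks of sizes $d,d,2d,4d,\dots$, the last possibly incomplete.

After the first block, a block of size $j$ has entries at most $j^{-1/2}$ in magnitude. By \eqref{eq:flat}, it contributes at most $\sqrt{L(n+rd)}$ to $\|P_EA_w\|_F$. For the first block $J$, write $A_i=z_iz_i^T-D_i$ and use
\[
\Big\|\sum_{i\in J}w_iP_Ez_iz_i^T\Big\|_F^2\le\Big\|\sum_{i\in J}z_iz_i^T\Big\|\sum_{i\in J}w_i^2\|P_Ez_i\|^2\le Lrd,\qquad
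\Big\|\sum_{i\in J}w_iP_ED_i\Big\|_F^2\le C\sigma^4rd .
\]
The triangle inequality over the blocks completes the proof.
\end{proof}

\subsection{Cross terms}

\begin{lemma}
For a fixed symmetric $W$ with $\|W\|\le2$, each half has bounded cross terms for $W$ with high probability.
\end{lemma}

\begin{proof}
Throughout, $\xi\lesssim a$ means that $\|\xi\|_{L^q}\le La$ for all $q=O(\ell)$. Thus $\|z_i\|\lesssim\sqrt d$, and $|z_i^TWz_j|\lesssim\sqrt d$ for $i\ne j$.

\emph{Removing the top eigenspace.} Consider the quadratic form $Q\mapsto\E\ip{zz^T}Q^2$ on symmetric matrices. Let $\mathcal B$ be the span of its top $m$ eigenvectors, and let $\lambda$ be its $m$-th eigenvalue. Write $zz^T=Y(z)+Y'(z)$, where $Y'(z)$ is the projection onto $\mathcal B$. By Lemma~\ref{lem:decomp}, \eqref{eq:HW} and $m\le d$, we have $\|Y'(z)\|_F\lesssim\sqrt d$. In particular $m\lambda\le\E\|Y'(z)\|_F^2\le Ld$. Because $\mathcal B$ is spanned by eigenvectors, every matrix $Q$ satisfies
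\begin{equation}\label{eq:Y}
\E\ip{Y(z)}Q^2\le\min\big\{\lambda\|Q\|_F^2,\ \E\ip{zz^T}Q^2\big\}.
\end{equation}

Define the matrix kernel $k(x,y)=Y(y)WY(x)$, so that $k(y,x)=k(x,y)^T$. Since $\|Y(z)\|_F\le\|z\|^2$, for all $i,j$, equal or not,
\begin{equation}\label{eq:diff}
\|z_jz_j^TWz_iz_i^T-k(z_i,z_j)\|\le2\|Y'(z_j)\|\|z_i\|^2+2\|z_j\|^2\|Y'(z_i)\|\lesssim d^{3/2}.
\end{equation}
Let $V=\{(z_i^TQz_i)_{i\le n}:Q\in\mathcal B\}$, which has dimension at most $m$. If the columns of $U$ are orthogonal to $V$, then $\sum_iY'(z_i)\otimes u_i=0$. By Lemma~\ref{lem:contract},
\[
\sum_{i,j}u_i^Tz_jz_j^TWz_iz_i^Tu_j=\sum_{i,j}u_i^Tk(z_i,z_j)u_j .
\]
By \eqref{eq:diff}, with high probability the diagonal terms of the two sides differ in total by at most $Ld^{3/2}\|U\|_F^2$, and $d^{3/2}\le nd/m$. So it suffices to show that the block matrix $\mathbf K=(k(z_i,z_j)\mathbf 1\{i\ne j\})_{i,j}$ satisfies $\|\mathbf K\|\lesssim nd/m$.

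\emph{Three bounds on the kernel.}
\begin{enumerate}
\item[(a)] The integral operator with kernel $k$, acting on square-integrable $\R^d$-valued functions of $z$, is symmetric and has norm at most $2\lambda$. This follows from Lemma~\ref{lem:contract}, since \eqref{eq:Y} gives $\|\E\,Y(z)\otimes f(z)\|_F^2\le\lambda\E\|f(z)\|^2$.
\item[(b)] For fixed $x$, we have $\|\E\,k(x,z)k(x,z)^T\|\le C\sigma^4\|x\|^4$. Indeed, let $v_a$ be the rows of $Y(x)W$ and let $u$ be a unit vector. By \eqref{eq:Y},
\[
\E\|Y(x)WY(z)u\|^2\le\sum_a\E\ip{v_a}z^2\ip uz^2\le C\sigma^4\|Y(x)\|_F^2 .
\]
\item[(c)] For $i\ne j$, we have $\|k(z_i,z_j)\|\lesssim d^{3/2}$, by \eqref{eq:diff} and $|z_i^TWz_j|\lesssim\sqrt d$.
\end{enumerate}

\emph{The norm of $\mathbf K$.} We follow the usual argument for random submatrices \citep{Tr}. The matrix $\mathbf K$ is four times the average of its restrictions to $J\times J^c$ over all $J\subseteq[n]$. So we may fix $J$. Let $C(y)$ be the block column $(k(z_i,y))_{i\in J}$. The squared norm of the restriction is $\|\sum_{j\notin J}C(z_j)C(z_j)^T\|$. We apply Lemma~\ref{lem:ros} three times.

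First, fix $j\notin J$ and condition on $z_j$. By (b) and (c),
\[
\|C(z_j)\|^2=\Big\|\sum_{i\in J}k(z_j,z_i)k(z_j,z_i)^T\Big\|\lesssim nd^2+d^3 .
\]
Second, let $O_i$ map $u\in\R^d$ to the function $k(\cdot,z_i)u$. These functions lie in a fixed space of dimension at most $d^3$. The matrix $\E_zC(z)C(z)^T$ has blocks $O_i^*O_{i'}$, so its norm is $\|\sum_{i\in J}O_iO_i^*\|$. Now $\E O_iO_i^*$ is the square of the operator in (a), and $\|O_i\|^2\le C\sigma^4\|z_i\|^4$ by (b). Hence
\[
\|\E_zC(z)C(z)^T\|\lesssim n\lambda^2+d^2 .
\]
Third, condition on $(z_i)_{i\in J}$ and combine the last two displays:
\[
\Big\|\sum_{j\notin J}C(z_j)C(z_j)^T\Big\|\lesssim n^2\lambda^2+nd^2+d^3 .
\]
Since $\lambda\le Ld/m$, $m^2\le n$ and $d\le n$, the right side is at most $L(nd/m)^2$.
\end{proof}

\end{document}
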